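# The near-critical scaling limit of the planar random-cluster model and the Potts energy field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cluster weight $q\in(1,4]$, we prove that the near-critical random-cluster model on $\mathbb Z^2$ has a scaling limit whenever the critical model has one. The limit is given by an explicit formula in terms of the critical limit. It is rotation invariant, and conformally covariant when the critical limit is conformally invariant. When the mixing-rate exponent is less than $1$, we also construct the energy field as a random distribution and show that its exponential is the density of the near-critical limit. Combined with results on the critical model, this settles conjectures of Garban and Kupiainen on the Ising and Potts models in the quad-crossing topology.

## 1. Introduction

### 1.1 Previous results

Garban, Pete and Schramm [GPS1, GPS2] constructed the near-critical scaling limit of triangular-lattice percolation by switching pivotal points. For $q>1$, pivotal points do not govern the near-critical regime [DGP, DM]. Duminil-Copin and Manolescu [DM] identified the near-critical window and proved estimates up to constants inside it. These give nontrivial subsequential limits.

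For $q=2$, Park [Pa] proved convergence of the massive fermionic observable. The preprint [O2] proves convergence of one FK interface to a massive $\mathrm{SLE}_{16/3}$, and Feng [Fe] proves absolute continuity for one spin interface.

Garban and Kupiainen [GK] proved that every subsequential limit of the full near-critical FK-Ising model is locally singular with respect to the critical limit. This is strong evidence that the Ising energy field is not a random distribution. They conjectured that the near-critical Ising limit is unique (Conjecture 1). For $q=3,4$ they conjectured that the near-critical limit exists and is absolutely continuous (Conjecture 3), and predicted that the energy field does exist.

To my knowledge, the full thermal scaling limit had not been constructed for any $q>1$.

### 1.2 Results

Fix $q\in(1,4]$. Let $\phi_p$ be the infinite-volume measure and $\phi=\phi_{p_c}$, where $p_c/(1-p_c)=\sqrt q$. Let $\mathcal C(\Lambda_N)$ be the left-right crossing of $\Lambda_N=[-N,N]^2$. Put
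$$\epsilon_x=\tfrac12\sum_{e\ni x}\omega_e,\qquad D(N)=\operatorname{Cov}_\phi(\epsilon_0,\mathcal C(\Lambda_N)),\qquad \tau_N=\frac1{N^2D(N)}.$$
Define $p=p_N(\lambda)$ by $p/(1-p)=\sqrt q\,e^{\lambda\tau_N}$. This is the window of [DM].

A *profile* is a bounded, compactly supported, Riemann integrable function $f$. Set
$$\mathcal E_N(f)=\tau_N\sum_x f(x/N)(\epsilon_x-\phi[\epsilon_x]),\qquad \phi_{N,f}\propto e^{\mathcal E_N(f)}\phi .$$
As in [GK], we regard $\omega/N$ as a point of the compact quad-crossing space of Schramm and Smirnov [SS].

**Theorem 1 (existence).** *Suppose that, along some sequence $N\to\infty$, the law of $\omega/N$ under $\phi$ converges to $\mathbb P_0$. Then, along the same sequence:*

1. *for every profile $f$, its law under $\phi_{N,f}$ converges to a law $\mathbb P_f$;*
2. *whenever $\lambda_N\to\lambda\in\mathbb R$, its law under $\phi_{p_N(\lambda_N)}$ converges to a law $\mathbb P_\lambda$.*

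*These limits are determined by $\mathbb P_0$, through (7.3). The laws $\mathbb P_\lambda$ are pairwise distinct and invariant under translations and rotations.*

By compactness, every subsequential near-critical limit is therefore rotation invariant, with no hypothesis.

**Theorem 2 (covariance).** *Suppose that the critical model converges along all $N$. Then $D$ is regularly varying, with some index $-\iota>-2$, and dilation by $s$ maps $\mathbb P_\lambda$ to $\mathbb P_{s^{\iota-2}\lambda}$.*

*Let $\Psi:\Omega\to\Omega'$ be conformal. Suppose that critical measures in these two domains also converge, to laws with $\Psi_*\mathbb P_0^\Omega=\mathbb P_0^{\Omega'}$. Then Theorem 1(1) holds in each domain, for profiles compactly supported in it, and*
$$\Psi_*\,\mathbb P^\Omega_{|\Psi'|^{2-\iota}f\circ\Psi}=\mathbb P_f^{\Omega'}.$$

**Theorem 3 (energy field).** *Suppose that the critical model converges along all $N$.*

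*(a) If $\iota<1$, then $(\omega/N,\mathcal E_N)$ converges under $\phi$ to a pair $(\omega,\mathcal E)$, where $\mathcal E\in H^{-2}_{\rm loc}$ is a nonzero measurable function of $\omega$. The moments of $\mathcal E$ are the integrals of the limiting energy correlations. For every profile $f$, the variable $\mathcal E(f)$ has all exponential moments, and*
$$\frac{d\mathbb P_f}{d\mathbb P_0}=\frac{e^{\mathcal E(f)}}{\mathbb E_0[e^{\mathcal E(f)}]}.$$
*The laws $\mathbb P_\lambda$ are mutually absolutely continuous in every bounded region.*

*(b) If $\iota>1$ or $q=2$, the laws $\mathbb P_\lambda$ are pairwise singular in every nonempty open set.*

**Status of the hypotheses.** The number $\iota$ is the mixing-rate exponent of [DM]. Convergence of the critical loops to $\mathrm{CLE}_\kappa$, where $\sqrt q=-2\cos(4\pi/\kappa)$, implies convergence of quad crossings. It also gives $\iota=3\kappa/8-1$ [LWZ, Pei], so that $\iota<1$ exactly when $q>2$. This convergence is proved for $q=2$ in [KS2] and for $q=4$ in [ADHLM]. The recent preprint [O1] gives it in the whole plane for all $q\in[1,4]$. We use these papers only to verify the hypotheses above. The consequences are:

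- The FK-Ising model at $\beta_c+\lambda/N$ has a unique scaling limit (see the end of Section 7).
- The energy field and the locally absolutely continuous near-critical limit exist for $q=4$.
- Given [O1] and [Pei], the limit exists for all $q\in(1,4]$, and it is locally absolutely continuous exactly when $q>2$. This includes $q=3$.

We do not treat the spin-loop and magnetization topologies of [GK, Conjecture 1]. For $q=3,4$, our window $\tau_N$ equals the conjectured $N^{-6/5}$ and $N^{-3/2}$ up to a slowly varying factor.

**Method.** We first show that, seen from far away, every increasing local observable is a multiple of $\epsilon_x$. This makes energy correlations into functionals of $\mathbb P_0$. We then switch the perturbation off in thin corridors and Taylor-expand separately in each remaining cell. After averaging in a cell, the remainder is small enough to sum over all cells, even when the limit is singular.

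## 2. Preliminaries

A region is identified with the edges it contains, and an event with its indicator. We write $\Lambda_r(x)=x+[-r,r]^2$, use the sup norm, and ignore roundings. Sums over scales are dyadic. Boundary conditions are partitions of the boundary vertices, ordered from free ($0$) to wired ($1$). We use FKG, comparison of boundary conditions and the domain Markov property freely. For the measure $\mu$ in use, $\bar X=X-\mu[X]$ and $\|X\|=\mu[|X|]$.

For an edge $e$ at the origin, let
$$\Delta(R)=\phi^1_{\Lambda_R}[\omega_e]-\phi^0_{\Lambda_R}[\omega_e],\qquad \Delta(r,R)=\Delta(R)/\Delta(r),$$
with $\Delta(R)=\Delta(1)$ for $R<1$. Let $A_4(r,R)$ be the event that at least two clusters of the restriction of $\omega$ to $\Lambda_R\setminus\Lambda_r$ cross this annulus. We use four known facts.

**(F1)** [DM, Theorem 1.6 and Proposition 1.8]. We have $D(R)\asymp\Delta(R)$ and
$$c(r/R)^{2-c}\le\Delta(r,R)\asymp\phi^1_{\Lambda_R}[\mathcal C(\Lambda_r)]-\phi^0_{\Lambda_R}[\mathcal C(\Lambda_r)].$$
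For $R\ge2r$, an event in $\Lambda_r$ and an event outside $\Lambda_R$ have $\phi$-covariance $O(\Delta(r,R))$. The lower bound implies $\sum_{|x|\le R}\Delta(|x|)\le CR^2\Delta(R)$.

**(F2)** [DM, Theorem 1.6(iv)]. We have $\phi[A_4(r,R)]\le C(r/R)^c\Delta(r,R)$.

In [DM] the left side is written as a ratio of four-arm probabilities. The two forms are related by the usual inequality $\phi[A_4(1,r)]\,\phi[A_4(r,R)]\le C\phi[A_4(1,R)]$, proved for $q<4$ in [DMT, §6].

For alternating arms, Kesten's proof of this inequality also works at $q=4$. Explore the interfaces crossing a dyadic annulus, in the direction of radius $r$. Call the annulus good if their endpoints are $\eta$-separated relative to its size. For small $\eta$ this has conditional probability at least $1-\delta$ [DM, §3]. Let $j$ and $k$ index the first good annuli inside and outside radius $r$. The preceding bad annuli cost $\delta^{j+k-2}$. The two explored regions are bounded by macroscopic open and dual arcs, which crossing estimates join with probability at least $c(\eta)c^{j+k}$. Take $\delta<c/2$ and sum.

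**(F3)** [DM, §1.4, Theorems 1.6 and 2.1, Corollary 1.7]. The correlation length satisfies $L(p)^2\Delta(L(p))\asymp|p-p_c|^{-1}$. Below this length RSW holds: rectangles of fixed shape are crossed with probability in $[c,1-c]$, uniformly in boundary conditions at a proportional distance. Moreover,
$$\frac d{dp}\phi_p[\mathcal C(\Lambda_m)]\ge c\sum_{\ell=m}^{L(p)}\ell\,\Delta(\ell)\Delta(m,\ell),$$
where this sum runs over integers.

Call $\mu$ *admissible at scale $L$* if it is either $\mu_\theta\propto e^{\sum\theta_x\epsilon_x}\phi$ with $\theta$ finitely supported, or $\phi_p$ with $p/(1-p)=\sqrt q\,e^\theta$, and if
$$\|\theta\|_\infty L^2\Delta(L)\le K_0.$$
Constants may depend on $K_0$. Such a $\mu$ is a random-cluster measure with edge-dependent weights. By monotonicity and (F3), it satisfies RSW at all scales $O(L)$. We write $\mu_B^\xi$ for the measure with these weights in $B$ and boundary condition $\xi$.

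**(F4)** [SS, Lemma A.1 and Corollary 5.2], adapted to FK measures as in [GK, Proposition 2.6]. By RSW, the probability that a small deformation of a quad changes its crossing is small, uniformly for fine meshes. In particular, crossing events are continuity sets of all subsequential limits.

**Averaging in a region.** Let $\pi_B$ be the partition of $\partial B$ given by connections *inside* $B$. Let $\mathcal G_B$ be generated by $\pi_B$ and the edges outside $B$. These $\sigma$-fields decrease as $B$ grows. Given $\mathcal G_B$, the configuration in $B$ has law $\mu^0_B[\,\cdot\mid\pi_B]$. So, for $X$ supported in $B$,
$$S_BX=\mu[X\mid\mathcal G_B]$$
is again supported in $B$, and does not depend on outside weights or boundary conditions.

Suppose the $B_i$ are disjoint, $X_i$ is supported in $B_i$, and $F$ is measurable for every $\mathcal G_{B_i}$. Conditioning on one $\mathcal G_{B_i}$ at a time gives
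$$\mu\Big[F\prod X_i\Big]=\mu\Big[F\prod S_{B_i}X_i\Big].\tag{2.1}$$
The crossing of a quad is $\mathcal G_B$-measurable whenever $B$ avoids its boundary.

## 3. Influence estimates

In this section $\mu$ is admissible and all scales are $O(L)$.

### 3.1 Circuits control densities

**Lemma 3.1.** *Let $V\subset B$ be topological discs, $\nu$ a random-cluster measure, $H$ an increasing $\mathcal G_B$-measurable function, and $\rho=\nu[H\mid\omega_V]$. Let $O$ be an increasing event forcing an open circuit around $V$ in $B\setminus V$. Let $O^*$ be a decreasing event forcing a dual one. Then*
$$\nu[H\mid O,\omega_V]\ge\max\rho,\qquad \nu[H\mid O^*,\omega_V]\le\min\rho .$$

*Proof.* Condition on the innermost open circuit and its interior. Opening all interior edges changes neither $H$ nor the law outside. So the conditional mean of $H$ is at least $\nu[H\mid\omega_V\equiv1]=\max\rho$. By FKG, conditioning further on $O$ can only increase it. The dual case is the same. ∎

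For $\xi\le\psi$, the density $H=d\mu_B^\psi/d\mu_B^\xi$ is increasing and depends only on $\pi_B$. Hence the density $\rho$ of the restrictions to $V$ satisfies
$$\mu_B^\psi[O^*]/\mu_B^\xi[O^*]\le\rho\le\mu_B^\psi[O]/\mu_B^\xi[O].\tag{3.1}$$
With RSW, this recovers the standard mixing property.

**(Mix)** If $\operatorname{dist}(V,\partial B)\ge\eta\operatorname{diam}V$, the laws of $\omega_V$ under $\mu$ and under all $\mu_B^\xi$ agree up to a factor $C_\eta$. In particular, $\|\prod X_i\|\le\prod C\|X_i\|$ if the $X_i$ are supported in boxes whose doubles are disjoint.

Consider $[-3r,3r]\times[2r,3r]$ and its rotations by right angles. Let $\mathcal R_r$ be the eight horizontal and vertical crossing events of these four rectangles. Let $O_r$ say that all four are crossed the long way, and $O_r^*$ that none is crossed the short way.

Both $\sum_{E\in\mathcal R_r}E-O_r$ and $\sum_{E\in\mathcal R_r}E+O_r^*$ are increasing. So, if $\nu$ satisfies FKG and $\nu[O_r],\nu[O_r^*]\ge c$, every increasing $g$ satisfies
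$$\nu[g\mid O_r]-\nu[g\mid O_r^*]\le C\sum_{E\in\mathcal R_r}\operatorname{Cov}_\nu(g,E).\tag{3.2}$$

Let $M(r,R)$ be the maximum of $|\rho-1|$ for $V=\Lambda_r$ and $B=\Lambda_R$, over all pairs of boundary conditions. For $R\ge4r$,
$$M(r,4R)\le C\sum_{E\in\mathcal R_r}\big(\mu^1_{\Lambda_{4R}}[E]-\mu^0_{\Lambda_{4R}}[E]\big)\le C\sum_{E\in\mathcal R_r,\,E'\in\mathcal R_R}\operatorname{Cov}_\mu(E,E').\tag{3.3}$$
The first inequality follows from (3.1). For the second, conditioning on outermost circuits gives $\mu^1_{\Lambda_{4R}}[E]\le\mu[E\mid O_R]$ and $\mu^0_{\Lambda_{4R}}[E]\ge\mu[E\mid O_R^*]$. Then apply (3.2).

### 3.2 Arms along a line

For $z$ on the boundary line of a half-plane, let $A_2(z;\rho,u)$ say that the Euclidean half-annulus about $z$ with radii $\rho,u$ has both an open and a dual crossing. We need a summed form of the classical half-plane two-arm bound.

**Lemma 3.2.** *If the points $z_i$ are $\rho$-separated and lie in a segment of length $u$ of the line, then $\sum_i\mu[A_2(z_i;\rho,u)]\le C$.*

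*Proof.* By splitting the family, assume that the points are $10\rho$-separated, the segment has length $u/10$, and $1\ll\rho\le u/100$. Let $W$ be the half-disc of radius $u/2$ about its midpoint. On $A_2(z_i;\rho,u)$, an interface enters $W$ through its circular side and reaches the $\rho$-disc about $z_i$ before leaving $W$. By RSW, the expected number of interfaces that reach any of these discs is bounded.

Explore the interface from a given entry point until it reaches a new disc, with centre $z$. Together with the segment from its tip to $z$, it splits $W$ into a part along its open side and a part along its dual side.

Inside the annulus of radii $2\rho,4\rho$ about $z$, ask for an open path from the line to the interface in the first part, and a dual one in the second. The boundary condition along the interface is favourable in both cases, as in [KS1]. So RSW gives conditional probability at least $c$. These paths force the interface to leave $W$ before it reaches another new disc. Thus, once an interface reaches a disc, the number of discs it visits has a geometric tail. ∎

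### 3.3 Consequences of two bounds

Consider the following bounds, for all centres and all $R\ge2r$:
$$M(r,R)\le C\Delta(r,R),\qquad \mu[A_4(r,R)]\le C(r/R)^c\Delta(r,R).\tag{3.4}$$

For a function $h$ of the boundary condition on $\Lambda_r$, put $T_{r,R}h(\xi)=\mu^\xi_{\Lambda_R}[h(\zeta)]$. Here $\zeta$ is the condition induced by $\xi$ and the edges outside $\Lambda_r$. Write $\operatorname{osc}h=\max h-\min h$. For $X$ supported in $\Lambda_R$, let $\operatorname{osc}_RX$ be the oscillation of $\xi\mapsto\mu^\xi_{\Lambda_R}[X]$.

A *test function at scale $R$* is a function, bounded by $1$, of the numbers of crossing components of $\omega\cap RU_i$. The $U_i$ are finitely many fixed polygonal quads or square annuli.

**Lemma 3.3.** *Assume (3.4) up to scale $R$.*

*(a) $\operatorname{osc}T_{r,R}h\le C\Delta(r,R)\operatorname{osc}h$.*

*(b) If $X$ is supported in $\Lambda_r$, then $\|S_{\Lambda_R}\bar X\|\le C\Delta(r,R)\|X\|$.*

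*(c) For a test function $F$ at scale $R$, there are numbers $I(x)\ge|\mu[F\bar\epsilon_x]|$ such that, for $A\subset\Lambda_{CR}$,*
$$\sum_{x\in A}I(x)\le C(|A|/R^2)^c\,R^2\Delta(R).$$
*If $F$ involves a single rectangle, the bound by $I(x)$ persists under any conditioning or boundary condition at distance at least $cR$ from $x$ and the rectangle.*

*Proof.* By (3.4) and (Mix), $\operatorname{osc}_sX\le C\Delta(r,s)\|X\|$ when $X$ is supported in $\Lambda_r$ and $s\ge2r$.

(a) Let $\zeta_s$ be the condition induced on $\Lambda_r$ by the edges of $\Lambda_s\setminus\Lambda_r$ alone. Off $A_4(r,s)$ we have $\zeta_s=\zeta_{2s}=\zeta$. Telescoping $h(\zeta)$ over $s$ gives
$$\operatorname{osc}T_{r,R}h\le C\operatorname{osc}h\sum_{r\le s\le R}\mu[A_4(r,s)]\,\Delta(s,R)\le C\Delta(r,R)\operatorname{osc}h .$$

(b) For any $|F|\le1$, let $F_s$ be $F$ evaluated after closing all edges of $\Lambda_s$. Let $\mathrm{Piv}_s$ be the event that some change in $\Lambda_s$ changes $F$. Both depend only on edges outside $\Lambda_s$. Therefore
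$$\begin{aligned}|\mu[(F-F_r)\bar X]|&\le C\|X\|\,\mu[\mathrm{Piv}_{2r}],\\ |\mu[(F_s-F_{2s})\bar X]|&\le2\operatorname{osc}_sX\;\mu[\mathrm{Piv}_{2s}],\\ |\mu[F_s\bar X]|&\le\operatorname{osc}_sX .\end{aligned}\tag{3.5}$$
Take $F=\operatorname{sign}(S_{\Lambda_R}\bar X)$. It is a function of $\pi_{\Lambda_R}$, so $\mathrm{Piv}_s\subset A_4(s,R)$. Telescoping from scale $2r$ gives the bound $C\|X\|\sum_s\Delta(r,s)(s/R)^c\Delta(s,R)$, which proves (b).

(c) By (3.5) centred at $x$, we may take
$$I(x)=C\Delta(R)+C\sum_{s\le R}\Delta(s)\,\mu[\mathrm{Piv}_s(x)].$$
The conditional statement follows from (Mix).

It suffices to bound the pivotal probabilities for one polygon. Let $x$ be at distance about $\rho$ from its boundary and about $u$ from its corners and marked points, rounded up so that $s\le\rho\le u$. Let $z$ be a boundary point within $C\rho$ of $x$.

Pivotality forces $A_4(s,\rho/C)$ around $x$. It also forces $A_2(z;C\rho,u/C)$. Indeed, without an open crossing of the half-annulus, no crossing component is affected. Without a dual crossing, an open path from the side to itself shields the change.

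For given $\rho,u$, use $\rho$-separated points $z$, each serving $O(\rho^2)$ points $x$. By (Mix), Lemma 3.2 and (F1),
$$\sum_x\mu[\mathrm{Piv}_s(x)]\le C\sum_{s\le\rho\le u\le CR}\rho^2(s/\rho)^c\Delta(s,\rho)\le CR^2(s/R)^{c'}\Delta(s,R).$$
So scale $s$ contributes at most $CR^2\Delta(R)\min\{|A|/s^2,(s/R)^{c'}\}$ to $\sum_{x\in A}I(x)$. Sum over $s$. ∎

## 4. Stability for inhomogeneous weights

For constant weights, stability of the mixing rate is proved in [DM]. Random weights are studied in [AM]. We give a direct proof of the version we need, by a bootstrap in the style of Kesten.

**Proposition 4.1.** *Every measure admissible at scale $L$ satisfies (3.4) up to scale $L$.*

*Proof.* The bounds concern the weights in one box, so we may assume $\theta$ finitely supported. We may also assume $K_0$ small. Indeed, by (F1) this amounts to replacing $L$ by $cL$, and (3.4) extends over a bounded ratio of scales at the cost of a constant.

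We prove by induction on dyadic $R_0\le L$, for all such $\theta$ and all centres, that
$$M(r,R)\le C_1\Delta(r,R)\qquad(2r\le R\le R_0),\tag{4.1}$$
$$\max_\xi\mu^\xi_{\Lambda_{2Kr}}[A_4(r,Kr)]\le C_2K^{-c}\Delta(r,Kr)\qquad(Kr\le R_0).\tag{4.2}$$
The constants are chosen in the order $C_1,C_2,K,K_0$. For $R_0=1$ there is nothing to prove.

For large $K$, multiplying (4.2) over successive annuli gives the four-arm bound in (3.4), with a smaller exponent. Thus the induction hypothesis makes Lemma 3.3 available up to scale $100R_0$, with constants $C'$ depending on $C_1,C_2,K$. We now pass to $2R_0$.

For (4.2), restrict $\theta$ to $\Lambda_{2Kr}$. Differentiating along $\mu_{u\theta}$, $0\le u\le1$, and using Lemma 3.3(c) gives
$$|\mu_\theta[A_4(r,Kr)]-\phi[A_4(r,Kr)]|\le C'K_0.$$
For small $K_0$, (F2) and (Mix) give (4.2), with $C_2$ depending only on $q$.

For (4.1), bounded ratios are covered by (Mix). So we estimate $M(r,4R)$ for $R\ge10^3r$, with $\theta$ restricted to $\Lambda_{4R}$. For $E\in\mathcal R_r$, $E'\in\mathcal R_R$ and $\mu=\mu_{u\theta}$,
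$$\frac d{du}\operatorname{Cov}_\mu(E,E')=\sum_x\theta_x\,\mu[\bar E\bar E'\bar\epsilon_x].$$
We bound the sum of $|\mu[\bar E\bar E'\bar\epsilon_x]|$ in three ranges.

- If $|x|\le10r$, Lemma 3.3(a) bounds the term by $C'\Delta(r,R)\operatorname{osc}_{20r}(\bar E\bar\epsilon_x)$. By (c), these terms sum to at most $C'\Delta(r,R)r^2\Delta(r)$.
- If $10r<|x|=s\le R/10$, replace $\bar E$ by $S_{\Lambda_{s/3}}\bar E$ and condition outside $\Lambda_{s/3}(x)$. This gives $\operatorname{osc}_{2s}(\bar E\bar\epsilon_x)\le C'\Delta(r,s)\Delta(s)$. By (a), the term is at most $C'\Delta(r,R)\Delta(s)$.
- If $|x|>R/10$, replace $\bar E$ by $S_{\Lambda_{R/100}}\bar E$, whose norm is at most $C'\Delta(r,R)$. Then apply (c) to $\bar E'$, conditionally on $\Lambda_{R/100}$.

The total is at most $C'\Delta(r,R)R^2\Delta(R)$. With (F1), we get $\operatorname{Cov}_{\mu_\theta}(E,E')\le(C+C'K_0)\Delta(r,R)$. For small $K_0$, (3.3) gives (4.1), with $C_1$ depending only on $q$. ∎

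Lemma 3.3 now holds for all admissible measures.

## 5. Every increasing observable looks like the energy

In this section the weights are critical. The next theorem plays the role of the ratio limit theorems of [GPS1]. The use of two crossing clusters in its proof is inspired by the four-petal domains of [DM].

**Theorem 5.1.** *For every $\eta>0$ there is $K$ such that the following holds for large $r$. If $g$ is increasing, supported in $\Lambda_r$ and valued in $[0,1]$, there is $a\in[0,C]$ with*
$$\operatorname{osc}_R\big(g-a\,\epsilon_0/\Delta(r)\big)\le\eta\,\Delta(r,R)\qquad\text{for all }R\ge Kr.$$

The main step is a positivity statement across one scale.

**Lemma 5.2.** *Let $T=T_{r,100r}$. For every $\eta>0$ there is $b>0$ such that the following holds for large $r$. Let $h$ be increasing and $[0,1]$-valued, with $\operatorname{osc}Th\ge\eta$. Let $\xi\le\psi$ be boundary conditions on $\Lambda_{100r}$ with $\phi^\psi[\epsilon_0]-\phi^\xi[\epsilon_0]\ge\eta\Delta(r)$. Then $Th(\psi)-Th(\xi)\ge b$.*

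*Proof.* Put $\nu=\phi^\xi_{\Lambda_{100r}}$, $H=d\phi^\psi/d\nu$ and $A=\Lambda_{10r}\setminus\Lambda_{5r}$. Let $\nu_a$ and $\operatorname{Cov}_a$ refer to $\nu$ conditioned on $\omega_A=a$.

*Step 1: exactly two crossing clusters.* Consider $[5r,10r]\times[-r,r]$ and its rotations by right angles. Let $G_0$ say that the left and right rectangles contain open crossings of $A$, and that the top and bottom ones contain dual crossings. Let $G\subset G_0$ require also that exactly two clusters of $\omega_A$ cross $A$.

We have $\nu[G_0]\ge c$ by RSW. Condition on two given subgraphs being distinct clusters of $\omega_A$ that cross the left and right rectangles. The absence of a third crossing cluster is decreasing in the remaining edges. It has probability at least $c$, by comparison with $\phi_A^1$. By FKG it is positively correlated with the dual crossings. Summing over the pair of subgraphs, which is unique on $G$, gives $\nu[G]\ge c$.

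*Step 2: a product lower bound.* For $a\in G$, let $J_{\rm in}$ say that the two clusters are connected in $\Lambda_{10r}$. Let $J_{\rm out}$ say that they are connected using $\xi$ and edges outside $\Lambda_{5r}$. Define two increasing $[0,1]$-valued functions:
$$g_{\rm in}=h(\zeta),\qquad g_{\rm out}=c\,\nu[H\mid\omega_{\Lambda_{50r}}],$$
where $\zeta$ is induced on $\Lambda_r$ by $\omega$ and $\xi$. We claim that
$$Th(\psi)-Th(\xi)\ge c\sum_{a\in G}\nu[a]\operatorname{Cov}_a(g_{\rm in},J_{\rm in})\operatorname{Cov}_a(g_{\rm out},J_{\rm out}).\tag{5.1}$$

The conditional mean of $h$ given $\omega_A=a$ increases with $a$ and with the boundary condition. So $Th(\psi)-Th(\xi)$ is at least the $\nu$-average of its increment from $\xi$ to $\psi$ at fixed $a$. All these increments are nonnegative.

For $a\in G$, only two conditions $\zeta^0\le\zeta^1$ can be induced on $\Lambda_{5r}$, according to whether the two clusters are joined outside. Put $d(a)=T_{r,5r}h(\zeta^1)-T_{r,5r}h(\zeta^0)$. The increment at $a$ is at least
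$$d(a)\big(\phi^\psi[J_{\rm out}\mid a]-\nu_a[J_{\rm out}]\big)=d(a)\frac{\operatorname{Cov}_a(H,J_{\rm out})}{\nu_a[H]}\ge c\,d(a)\operatorname{Cov}_a(g_{\rm out},J_{\rm out}).$$
The last step uses (Mix), and FKG conditionally on $\Lambda_{50r}$.

Next, $\phi^{\zeta^1}\propto q^{J_{\rm in}}\phi^{\zeta^0}$. Hence every increasing $g$ satisfies
$$\phi^{\zeta^1}[g]-\phi^{\zeta^0}[g]\ge(1-1/q)\operatorname{Cov}_{\phi^{\zeta^i}}(g,J_{\rm in}),\qquad i=0,1.$$
Since $g_{\rm in}$ also increases with $i$, its covariance with $J_{\rm in}$ given the outside of $\Lambda_{5r}$ is at most $Cd(a)$. Its conditional mean has oscillation at most $d(a)$. So $\operatorname{Cov}_a(g_{\rm in},J_{\rm in})\le Cd(a)$, which proves (5.1).

*Step 3: correlation with a rectangle.* Conditioning on outermost circuits gives
$$\nu_a[g_{\rm in}\mid O_r]-\nu_a[g_{\rm in}\mid O_r^*]\ge Th(1)-Th(0)\ge\eta .$$
For $\rho=\nu[H\mid\omega_{\Lambda_{10r}}]$, Lemma 3.3(b) gives
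$$\eta\Delta(r)\le\nu[(\rho-1)S_{\Lambda_{10r}}\bar\epsilon_0]\le C\Delta(r)\operatorname{osc}\rho .$$
So, by Lemma 3.1, $\nu_a[g_{\rm out}\mid O_{10r}]-\nu_a[g_{\rm out}\mid O_{10r}^*]\ge c\eta$.

By (3.2), for every $a$ there are $E\in\mathcal R_r$ and $E'\in\mathcal R_{10r}$ such that $\operatorname{Cov}_a(g_{\rm in},E)$ and $\operatorname{Cov}_a(g_{\rm out},E')$ are at least $\eta'=c\eta$.

*Step 4: from a rectangle to $J$.* Let $(E,J)$ belong to $\mathcal R_r\times\{J_{\rm in}\}$ or $\mathcal R_{10r}\times\{J_{\rm out}\}$. We find $b'>0$ such that, for $a$ in a subset of $G$ of measure at least $\nu[G]/2$, for all sixteen pairs and all increasing $[0,1]$-valued $g$,
$$\operatorname{Cov}_a(g,E)\ge\eta'\quad\Longrightarrow\quad\operatorname{Cov}_a(g,J)\ge b'.\tag{5.2}$$
With (5.1) and Step 3, this proves the lemma.

Let $Q$ be the rectangle of $E$. On the same side of $A$ as $Q$, and within $\Lambda_{40r}$, draw four disjoint corridors of fixed shape. Each is attached squarely to a whole side of $Q$ and to the end of one rectangle of Step 1. Two *open corridors* link the sides joined by $E$ to the left and right rectangles. Two *dual corridors* link the other sides to the top and bottom rectangles. This is possible because the types alternate at both ends.

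Let $U_1$ say that open crossings of the left and right rectangles are joined through $Q$ and the open corridors. Let $U_2$ be the corresponding dual event. On $G$, we have $U_1\subset J$ and $U_2\subset J^c$. For $J_{\rm out}$, note that the dual path also cuts one of the clusters off from $\partial\Lambda_{100r}$.

Put $V_1=A\cup Q$, and let $V_2$ be $V_1$ together with the open corridors. Define
$$B_1=G\cap E\cap\{\nu[U_1\mid\omega_{V_1}]<c_1\},\qquad B_2=G\cap E^c\cap\{\nu[U_2\mid\omega_{V_2}]<c_2\}.$$

Each $\nu[B_i]$ can be made arbitrarily small by decreasing $c_i$, uniformly in $\xi$ and large $r$. To see this for $B_1$, lengthen the three rectangles by $\delta r$ into the corridors, and narrow them by $\delta r$ on each side. Let $E_\delta$ say that the three new rectangles are crossed. By (F4), outside an event of probability $o_\delta(1)$, the event $G\cap E$ implies $\nu[E_\delta\mid\omega_{V_1}]\ge1/2$. Open paths across the protruding ends and along the corridors, at distance $c\delta r$ from $V_1$, turn $E_\delta$ into $U_1$. So FKG and RSW give
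$$\nu[U_1\mid\omega_{V_1}]\ge c(\delta)\,\nu[E_\delta\mid\omega_{V_1}].$$
The dual case is identical.

Choose $c_1$ and then $c_2$ so that $\nu[B_1]\le10^{-4}\eta'\nu[G]$ and $\nu[B_2]\le10^{-4}c_1\eta'\nu[G]$. By Markov's inequality, on at least half of $G$ we have, for all sixteen pairs,
$$\nu_a[B_1]\le\eta'/16,\qquad \nu_a[B_2]\le c_1\eta'/16.$$

Fix such an $a$, and let $\nu'\propto(1+g)\nu_a$. Its density lies in $[1/2,2]$, also after any conditioning on edges. By FKG and monotonicity, we can sample $\omega\sim\nu_a$ and $\omega'\sim\nu'$ region by region with $\omega\le\omega'$, each from its own conditional law.

- Sample $Q$. Since $\nu'[E]-\nu_a[E]\ge\eta'/2$, with probability at least $\eta'/4$ we have $\omega'\in E\setminus B_1$ and $\omega\notin E$.
- Sample the open corridors. With total probability at least $c_1\eta'/8-c_1\eta'/16$, we also have $\omega'\in U_1$ and $\omega\notin B_2$.
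- Sample the rest. With conditional probability at least $c_2$, we get $\omega\in U_2$.

Thus $\operatorname{Cov}_a(g,J)\ge\nu'[J]-\nu_a[J]\ge c_1c_2\eta'/16$, which is (5.2). ∎

*Proof of Theorem 5.1.* We use a Doeblin-type subtraction. Put $r_j=100^jr$ and
$$\hat T_j=\frac{T_{r_j,r_{j+1}}}{\Delta(r_j,r_{j+1})},\qquad v_j(\xi)=\frac{\phi^\xi_{\Lambda_{r_j}}[\epsilon_0]}{2\Delta(r_j)}.$$
Then $v_j$ is increasing, $\operatorname{osc}v_j=1$ and $\hat T_jv_j=v_{j+1}$. By Lemma 3.3(a), any product of consecutive $\hat T_j$ multiplies oscillations by at most a fixed $C_*\ge1$. Assume $\eta\le1/(2C_*)$, and let $h_0(\xi)=\phi_{\Lambda_r}^\xi[g]$.

For a suitable $b=b(\eta)>0$, we construct increasing functions $h_j$ with
$$\hat T_{j-1}\cdots\hat T_0h_0=h_j+jb\,v_j+e_j.\tag{5.3}$$
Here $e_j$ is a sum of $j$ terms, each the image under a product of $\hat T$'s of a function of oscillation at most $b\eta$. So $\operatorname{osc}e_j\le jb/2$. Evaluating (5.3) between the wired and free conditions gives
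$$\operatorname{osc}h_j+jb/2\le C_*.\tag{5.4}$$

Stop if $\operatorname{osc}\hat T_jh_j\le\eta$. Otherwise put $w=\hat T_jh_j-bv_{j+1}$, and take $\xi\le\psi$. If $v_{j+1}(\psi)-v_{j+1}(\xi)\ge\eta$, Lemma 5.2 applied to $(h_j-\min h_j)/C_*$ gives $w(\psi)\ge w(\xi)$. This fixes $b$. For the other pairs, $w(\psi)\ge w(\xi)-b\eta$, because $\hat T_jh_j$ is increasing.

Hence $h_{j+1}(\psi)=\max_{\xi\le\psi}w(\xi)$ is increasing, and $0\le h_{j+1}-w\le b\eta$. This gives (5.3) at step $j+1$.

By (5.4), the construction stops at some $j\le2C_*/b$. At that step $\operatorname{osc}\hat T_j(h_j+e_j)\le C\eta$. Lemma 3.3(a) now gives the theorem with $a=jb/2$, and with $C\eta$ in place of $\eta$. ∎

Let $g_{r,x}$ be the crossing indicator of $\Lambda_r(x)$, averaged over all rotations of this square about its centre. From now on, $o_t(1)$ denotes a quantity that tends to $0$ when first $N\to\infty$ and then $t\to0$.

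**Corollary 5.3.** *There are numbers $\alpha=\alpha(t,N)\asymp\Delta(tN)$ such that, for every fixed $\rho>0$,*
$$\big\|S_{\Lambda_{\rho N}(x)}(\bar\epsilon_x-\alpha\,\bar g_{tN,x})\big\|=o_t(1)\,\Delta(N).$$

*Proof.* Take $x=0$, $r=2tN$ and $R=\rho N$. Apply Theorem 5.1 to $g=g_{tN,0}$, with $\eta(t)\to0$ so slowly that $K\le t^{-1/2}$.

By (F1), the unrotated crossing has $\operatorname{osc}_R\ge c\Delta(r,R)$. By (F4) and (3.4), the same holds for a fixed interval of angles. All angles contribute nonnegatively to the wired-free difference, so $\operatorname{osc}_Rg\ge c\Delta(r,R)$. Hence $a\asymp1$. Put $\alpha=\Delta(r)/a$ and $X=\epsilon_0-\alpha g$.

Repeat the proof of Lemma 3.3(b) for $X$. At scales below $Kr$, apply (3.5) to $\epsilon_0$ and $\alpha g$ separately. This contributes at most $C(Kr/R)^c\Delta(R)$. At larger scales $\operatorname{osc}_sX\le C\eta\Delta(s)$, which contributes at most $C\eta\Delta(R)$. ∎

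## 6. Energy correlations

From now on $N$ runs along the sequence of Theorem 1. A *crossing function* $F$ is a function, bounded by $1$, of the crossings of finitely many polygonal quads by $\omega/N$. Let $\Gamma$ be the union of their boundaries. In the continuum, put
$$\sigma_t=\operatorname{Cov}_{\mathbb P_0}\big(\mathcal C([-1,1]^2),g_{t,0}\big).$$

**Proposition 6.1.** *Let $z_1,\dots,z_k\notin\Gamma$ be distinct, and let $x_j/N\to z_j$. Then both limits below exist and are equal:*
$$\Big\langle F\prod_j\mathcal E(z_j)\Big\rangle:=\lim_{N\to\infty}D(N)^{-k}\,\phi\Big[F\prod_j\bar\epsilon_{x_j}\Big]=\lim_{t\to0}\sigma_t^{-k}\,\mathbb E_0\Big[F\prod_j\bar g_{t,z_j}\Big].\tag{6.1}$$

*Proof.* Choose $\rho$ so that the boxes $\Lambda_{3\rho}(z_j)$ are disjoint and avoid $\Gamma$. Apply (2.1) in the boxes $\Lambda_{\rho N}(x_j)$, and replace one factor at a time. By Corollary 5.3, Lemma 3.3(b) and (Mix),
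$$D(N)^{-k}\phi\Big[F\prod\bar\epsilon_{x_j}\Big]=\Big(\frac{\alpha}{D(N)}\Big)^k\phi\Big[F\prod\bar g_{tN,x_j}\Big]+o_t(1),$$
and both sides are bounded. For fixed $t$, the last expectation converges by (F4).

For $k=1$, $x_1=0$ and $F=\mathcal C([-1,1]^2)$, the left side equals $1$. Hence
$$\sigma_t\,\alpha/D(N)=1+o_t(1).\tag{6.2}$$
So the two expressions in (6.1) differ by $o_t(1)$. The first does not depend on $t$ and the second does not depend on $N$. Therefore both converge, to the same limit. ∎

These correlations need not be integrable on the diagonals. Wick ordering repairs this, through a tree bound of the kind used in constructive field theory. For points $(x_i)_{i\in I}$, not necessarily distinct, let $W_I$ be the coefficient of $\prod_{i\in I}t_i$ in
$$\mathbf W_I=e^{\sum_{i\in I}t_i\epsilon_{x_i}}\big/\mu\big[e^{\sum_{i\in I}t_i\epsilon_{x_i}}\big].$$
Define
$$\mathcal F_I(R)=\sum_{\text{forests on }I}\Delta(R)^{\#\text{components}}\prod_{\text{edges }ij}\Delta(|x_i-x_j|).$$

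**Lemma 6.2.** *Let $\mu$ be admissible at scale $R\ge1$, and let $B$ contain every $\Lambda_R(x_i)$. Then $\|S_BW_I\|\le C_{|I|}\,\mathcal F_I(R)$.*

*Proof.* We induct on $|I|\ge1$, and constants may depend on $|I|$. Let $d$ be the diameter of the points and $s=\min(d,R)$. We first find a centred $\tilde W$, supported within distance $s+1$ of the points, with
$$S_{B'}\tilde W=S_{B'}W_I,\qquad \|\tilde W\|\le C\mathcal F_I(s),$$
for every $B'$ containing all $\Lambda_{s\vee1}(x_i)$. If $s$ is bounded, and in particular if $|I|=1$, take $\tilde W=W_I$.

Otherwise, by pigeonhole, choose $s'\in[cs,s/10]$ such that no pairwise distance lies in $(s',20s']$. The relation $|x_i-x_j|\le s'$ splits $I$ into at least two classes $I_j$. Let $B_j$ be the box of radius $2s'$ about a point of $I_j$. These boxes have disjoint doubles.

We have $\mathbf W_I=\prod\mathbf W_{I_j}/\mu[\prod\mathbf W_{I_j}]$. By (2.1), we may take for $\tilde W$ the coefficient of $\prod t_i$ in
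$$\prod_jS_{B_j}\mathbf W_{I_j}\Big/\mu\Big[\prod_jS_{B_j}\mathbf W_{I_j}\Big].$$
This coefficient is centred. Each term in its expansion corresponds to a partition of $I$ into sets $J$, each inside one class. The term is built from the factors $S_{B_j}W_J$. Each expectation in it, and the remaining random product, contains at most one factor per box. By (Mix) and induction, its norm is at most $C\prod_J\mathcal F_J(s')\le C\mathcal F_I(s)$.

If $d\ge R/10$, then $s\asymp R$ and we are done. Otherwise $s=d$. Any forest can be completed to a tree by edges of weight at least $\Delta(d)$, so
$$\mathcal F_I(d)\le C\Delta(d)\sum_{\text{trees}}\prod_{ij}\Delta(|x_i-x_j|).$$
Lemma 3.3(b), applied to $\tilde W$ between $\Lambda_{2d+1}(x_1)$ and $\Lambda_R(x_1)$, replaces $\Delta(d)$ by $\Delta(R)$. ∎

## 7. Proof of Theorem 1

By compactness and (F4), it suffices to prove that the expectation of every crossing function $F$ converges. Fix a profile $f$ and put $\theta_x=\tau_Nf(x/N)$. All measures below are admissible at scale $N$.

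Take small $\eta,w>0$. Tile the plane by squares of side $w$, with any fixed position and orientation. Keep the $m\le Cw^{-2}$ cells $Q_i$ that meet $\operatorname{supp}f$ and avoid $\Gamma$. Let $B_i^-\subset B_i\subset Q_i$ be concentric squares of sides $(1-2\eta)w$ and $(1-\eta)w$. We use the same letters for their dilates by $N$. Put
$$X_i=\sum_{x\in B_i^-}\theta_x\epsilon_x,\qquad \mu'\propto e^{\sum_iX_i}\phi .$$

**Step 1: removing the corridors.** We have switched off $\theta$ at $O((\eta+w)N^2)$ vertices. Linear interpolation of the weights and Lemma 3.3(c) give
$$|\phi_{N,f}[F]-\mu'[F]|\le C(\eta+w)^c.\tag{7.1}$$

**Step 2: expansion in one cell.** Define Wick powers by $e^{vX}/\mu[e^{vX}]=\sum_kv^k\,{:}X^k{:}_\mu/k!$. Sum Lemma 6.2 over positions in $B_i^-$, with $R=\eta wN/2$. By (F1), for admissible $\mu$,
$$\|S_{B_i}{:}X_i^k{:}_\mu\|\le C_{k,\eta}\big(\tau_N(wN)^2\Delta(wN)\big)^k\le C_{k,\eta}\,w^{ck}.$$
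Fix $n$, depending only on $q$, with $c(n+1)\ge3$. Under $\phi$, put
$$Y_i=\frac{S_{B_i}e^{X_i}}{\phi[e^{X_i}]},\qquad P_i=\sum_{k=0}^n\frac{{:}X_i^k{:}_\phi}{k!},\qquad R_i=S_{B_i}P_i-Y_i.$$

Let $\mu_u\propto e^{uX_i}\phi$, and let $|G|\le1$ be $\mathcal G_{B_i}$-measurable. Then $\frac{d^k}{du^k}\mu_u[G]=\mu_u[G\,{:}X_i^k{:}_{\mu_u}]$. So $-\phi[GR_i]$ is the Taylor remainder of order $n$ of $\mu_u[G]$ at $u=1$. Taking $G=\operatorname{sign}R_i$ gives
$$\|R_i\|\le C_\eta w^3.$$

**Step 3: multiplying the cells.** We have $Y_i\ge0$ and $\phi[Y_i]=1$. By (Mix), given the edges outside $Q_i$, the mean of $Y_i$ is at least $c_\eta$, and the mean of $|R_i|$ is at most $C_\eta w^3$ times that of $Y_i$. Put $Z=\phi[\prod Y_i]$. Treating one cell at a time gives $Z\ge c_\eta^m$ and
$$\Big\|\prod(Y_i+R_i)-\prod Y_i\Big\|\le\phi\Big[\prod(Y_i+|R_i|)\Big]-Z\le\big((1+C_\eta w^3)^m-1\big)Z.$$
By (2.1), $\phi[F\prod Y_i]=Z\mu'[F]$ and $\phi[F\prod(Y_i+R_i)]=\phi[F\prod P_i]$. The same holds with $F=1$. For $w$ small in terms of $\eta$, we obtain $\phi[\prod P_i]\ge Z/2$ and
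$$\Big|\mu'[F]-\frac{\phi[F\prod P_i]}{\phi[\prod P_i]}\Big|\le C_\eta w.\tag{7.2}$$

**Step 4: the limit at fixed $\eta,w$.** The expectation $\phi[F\prod P_i]$ is a finite combination of Riemann sums. Their integrands are $\prod_jf(x_j/N)$ times
$$D(N)^{-k}\,\phi\Big[F\prod_iW_{I_i}\Big],\qquad k=\sum_i|I_i|,$$
where $x_j=\lfloor Nz_j\rfloor\in B_i^-$ for $j\in I_i$.

Each $W_I$ is a polynomial in the $\bar\epsilon_{x_j}$ and their joint moments, and each index occurs once in each monomial. So the integrand converges almost everywhere, by Proposition 6.1. By (2.1), (Mix), Lemma 6.2 and (F1), it is bounded by a constant times
$$\sum_{\text{forests}}\prod_{jl}|z_j-z_l|^{-2+c},$$
which is integrable. By dominated convergence, $\phi[F\prod P_i]$ has a limit. It is built from the correlations (6.1), and we denote it by
$$\mathcal Z_{\eta,w}(F)=\Big\langle F\prod_i\sum_{k=0}^n\frac1{k!}\,{:}\Big(\int_{B_i^-}f\,\mathcal E\Big)^k{:}\Big\rangle .$$
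By (7.1) and (7.2), every limit point of $\phi_{N,f}[F]$ lies within $C(\eta+w)^c+C_\eta w$ of $\mathcal Z_{\eta,w}(F)/\mathcal Z_{\eta,w}(1)$. Hence the limit exists, and
$$\mathbb E_f[F]=\lim_{\eta\to0}\limsup_{w\to0}\frac{\mathcal Z_{\eta,w}(F)}{\mathcal Z_{\eta,w}(1)}.\tag{7.3}$$
By (6.1), the right side is determined by $\mathbb P_0$.

**Step 5: constant perturbations.** Let $\chi_M$ be the indicator of the disc of radius $2M$, and let $p=p_N(\lambda_N)$. The measures $\phi_p$ and $\phi_{N,\lambda_N\chi_M}$ have the same weights in $\Lambda_{MN}$.

If $p\le p_c$, the standard monotone coupling bounds the effect of boundary conditions on $F$ by
$$C\,\phi^1_{\Lambda_{MN},p}[\Lambda_{CN}\leftrightarrow\partial\Lambda_{MN}]\le CM^{-c},$$
by comparison with $p_c$. If $p\ge p_c$, use the dual model. Lemma 3.3(c) lets us replace $\lambda_N$ by $\lambda$ at fixed $M$. So $\phi_p[F]$ converges, and $\mathbb P_\lambda=\lim_{M\to\infty}\mathbb P_{\lambda\chi_M}$.

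The laws $\mathbb P_\lambda$ are distinct by (F3), applied with $m=cN$. The law $\mathbb P_0$ is translation invariant, and it is rotation invariant by [DKKMO]. Since $g_{t,z}$ is averaged over rotations, the correlations (6.1) inherit these symmetries. Formula (7.3) holds for every position and orientation of the cells, so $\mathbb P_\lambda$ inherits them too. ∎

**The Ising normalization.** For $q=2$ we have $\Delta(N)\asymp1/N$ [DM, Theorem 1.13]. It is classical that $N^2\operatorname{Cov}_\phi(\epsilon_0,\epsilon_{(N,0)})$ has a positive limit (see [CHI]). By Proposition 6.1, $ND(N)$ then has a positive limit too. So $\beta_c+\lambda/N$ corresponds to a convergent sequence $\lambda_N$.

**Colours.** For integer $q$, colour the clusters independently. Let $F(\omega)$ be the conditional probability of a given pattern of coloured crossings of polygonal quads. This $F$ is $\mathcal G_B$-measurable when $B$ avoids $\Gamma$. A box is pivotal for it only on the arm events in Lemma 3.3(c), or on $A_4(s,cN)$. It depends on edges outside $\Lambda_{MN}$ only on $A_4(CN,MN)$. So the proof applies to $F$: if coloured crossing probabilities converge at criticality, they converge throughout the window.

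## 8. Proof of Theorem 2

Apply Proposition 6.1 with $k=1$ and $F=\mathcal C([-s,s]^2)$. It shows that $D(sN)/D(N)$ converges for every $s>0$, and the limit is positive by (F1). So $D$ is regularly varying, with limit $s^{-\iota}$, and $\iota<2$ by (F1). Potter's bounds give $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $R/r\to\infty$.

Dilation by $s$ replaces $N$ by $N/s$, and $\tau_N/\tau_{N/s}\to s^{\iota-2}$. This gives the scaling rule. Scale invariance of $\mathbb P_0$ and (6.1) also give
$$\sigma_{st}/\sigma_t\longrightarrow\lim_ND(N/s)/D(N)=s^\iota\qquad(t\to0).$$

All our estimates are uniform in distant boundary conditions, and $S_B$ does not depend on them. Hence (6.1) and (7.3) hold in $\Omega$ and $\Omega'$, with the same $\sigma_t$ and with centring under the domain measure. They also hold when quads and cells are replaced by their images under a fixed conformal map. Indeed, Lemmas 3.2 and 3.3 use only that the sides are smooth and meet at nonzero angles, and Section 7 uses only the sizes and margins of the cells.

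The pullback of $g_{t|\Psi'(z)|,\Psi(z)}$ under $\Psi$ averages crossings of quads that lie within $O(t^2)$ of the rotated squares defining $g_{t,z}$. By (F4), the two lattice observables differ by $o_t(1)$ in $L^1$. By Lemma 3.3(b) and (6.2), exchanging them does not change (6.1). Therefore
$$\Big\langle (F\circ\Psi)\prod\mathcal E(z_j)\Big\rangle_\Omega=\prod|\Psi'(z_j)|^\iota\,\Big\langle F\prod\mathcal E(\Psi(z_j))\Big\rangle_{\Omega'}.$$
Changing variables in (7.3), with Jacobian $|\Psi'|^2$, proves the covariance. ∎

## 9. Proof of Theorem 3

### Part (a)

Fix $\gamma\in(\iota,1)$, so that $\Delta(r)\le C(N/r)^\gamma\Delta(N)$ for $r\le N$.

**Moments.** Let $d_i=N\wedge\min_{j\ne i}|x_i-x_j|$. Apply (2.1), (Mix) and Lemma 3.3(b) in the boxes $\Lambda_{d_i/10}(x_i)$, bounding the factors with $d_i\le100$ by a constant. This gives
$$\Big|\phi\Big[\prod_{i=1}^k\bar\epsilon_{x_i}\Big]\Big|\le C^k\prod_i\Delta(d_i).\tag{9.1}$$
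This is an inequality of Onsager type, and we integrate it as in [JSW]. With $\delta_i=1\wedge\min_{j\ne i}|z_i-z_j|$, and for bounded $U$,
$$\int_{U^k}\prod_i\delta_i^{-\gamma}\,dz\le C^kk^{\gamma k/2}.\tag{9.2}$$

To verify (9.2), draw an arrow from each point with $\delta_i<k^{-1/2}$ to its nearest neighbour. Almost everywhere, the arrows form a forest in which some edges are doubled. There are at most $4^kk^\ell$ such graphs with $\ell$ undirected edges. After extracting the factor $k^{\gamma k/2}$, each edge contributes at most
$$\int_{|z|<k^{-1/2}}(\sqrt k|z|)^{-2\gamma}dz\le C/k.$$
Summing over graphs proves (9.2).

Hence $|\phi[\mathcal E_N(f)^k]|\le(C_U\|f\|_\infty)^kk^{\gamma k/2}$ for $f$ supported in $U$. So all exponential moments of $\mathcal E_N(f)$ are bounded uniformly in $N$. The case $k=2$, applied to localized Fourier modes, gives tightness in $H^{-2}_{\rm loc}$. By dominated convergence,
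$$\phi\Big[\prod_j\mathcal E_N(f_j)\Big]\longrightarrow\int\prod_jf_j(z_j)\,\Big\langle\prod_j\mathcal E(z_j)\Big\rangle\,dz .$$

**Convergence and measurability.** By linearity, take $f\ge0$. Put $Z_x=\bar\epsilon_x-\alpha\bar g_{tN,x}$. The cross terms in $\phi[Z_xZ_y]$ are nonpositive by FKG. So (2.1), (Mix) and Lemma 3.3(b) give
$$\phi[Z_xZ_y]\le C\Delta(|x-y|)^2.$$
Consider the variance of $\tau_N\sum_xf(x/N)Z_x$. Pairs at distance at most $\rho N$ contribute at most $C\rho^{2-2\gamma}$. The other pairs contribute $o_t(1)$, by Corollary 5.3. With (6.2), this gives
$$\Big\|\mathcal E_N(f)-\sigma_t^{-1}N^{-2}\sum_xf(x/N)\,\bar g_{tN,x}\Big\|_{L^2}=o_t(1).$$
For fixed $t$, (F4) shows that the second term converges jointly with $\omega/N$. Therefore
$$\mathcal E(f)=\lim_{t\to0}\sigma_t^{-1}\int f(z)\,\bar g_{t,z}\,dz$$
exists in $L^2(\mathbb P_0)$, and $(\omega/N,\mathcal E_N)\to(\omega,\mathcal E)$.

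**Densities.** Uniform integrability of $e^{\mathcal E_N(f)}$ gives the formula for $d\mathbb P_f/d\mathbb P_0$. The field is nonzero, because $\mathbb P_\lambda\ne\mathbb P_0$ for $\lambda\neq0$.

By (Mix), the restrictions of $\phi_{p_N(\lambda)}$ and $\phi_{N,\lambda\chi_M}$ to $\Lambda_{MN/2}$ agree up to a factor independent of $N$. This bound passes to the limit. So in $[-M/3,M/3]^2$, the law $\mathbb P_\lambda$ is equivalent to $\mathbb P_{\lambda\chi_M}$, and hence to $\mathbb P_0$.

### Part (b)

We use the counting statistic of [GK]. Fix $\lambda<\lambda'$ and an open set. Let $Z$ count the crossed squares among about $t^{-2}$ disjoint squares of radius $t$ in this set. Put $m=tN$ and
$$\Sigma=m^{-2}\sum_{\ell=m}^N\ell\,\Delta(m,\ell)^2,$$
where $\ell$ runs over integers.

Two crossings at lattice distance $\ell\ge m$ have covariance at most $C\Delta(m,\ell)^2$, by (2.1), (Mix) and Lemma 3.3(b). So $\operatorname{Var}Z\le Ct^{-2}\Sigma$ under both measures. By (F3), the two means differ by at least
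$$c\,t^{-2}\tau_N\,m^2\Delta(m)\,\Sigma\asymp\Sigma/\Delta(m,N).$$
By Chebyshev's inequality, the total variation distance between the two laws of $Z$ is at least
$$1-C\,\frac{\Delta(m,N)^2}{t^2\,\Sigma}.$$
If $\iota>1$, then $\Delta(m,N)/t=o_t(1)$ and $\Sigma\ge c$. If $q=2$, then $\Delta(m,N)\asymp t$ and $\Sigma\asymp\log(1/t)$. In both cases, letting $N\to\infty$ and then $t\to0$ shows that $\mathbb P_\lambda$ and $\mathbb P_{\lambda'}$ are singular in the open set. ∎
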